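\documentclass[11pt, reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,mathtools}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Fil}{\mathrm{Fil}}
\newcommand{\gr}{\mathrm{gr}}
\newcommand{\gen}{\mathrm{gen}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\Spa}{\operatorname{Spa}}
\newcommand{\Spd}{\operatorname{Spd}}
\newcommand{\BB}{\mathbb{B}_{\mathrm{dR}}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\calM}{\mathcal{M}}
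\newcommand{\calN}{\mathcal{N}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calV}{\mathcal{V}}

\begin{document}

\title[Period domains along analytic subvarieties]{On the connectedness of $p$-adic period domains along analytic subvarieties.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the preimage of a $p$-adic period domain in any irreducible rigid space mapping to the flag variety is either empty, or dense and connected. The result extends to generic Newton strata for all isocrystals, cocharacters and local fields, and it lets us decide when two points of an arbitrary Newton stratum can be joined by analytic families.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
A $p$-adic period domain is an open subset of a flag variety whose complement is usually far from being an analytic subvariety. For Drinfeld's half-plane \cite{Dri76} the complement is $\mathbb{P}^1(\mathbb{Q}_p)$, and connectedness can be seen by hand. For the domains arising from the work of Rapoport--Zink \cite{RZ96}, connectedness was conjectured by Hartl \cite[Conjecture 6.5]{Har13}. It was proved for unramified Rapoport--Zink data by Chen \cite{Che14}, for basic isocrystals in unpublished work of Hansen--Weinstein, and in general by Gleason--Louren\c{c}o \cite{GL22}. Their theorem is a main input in the computation of the connected components of affine Deligne--Lusztig varieties by Gleason--Lim--Xu \cite{GLX22}.

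In this article we show that connectedness and density survive pullback to every irreducible analytic variety that meets the period domain. No general position is required, the variety need not be algebraic, and the local field may have either characteristic.

Let $F$ be a non-archimedean local field with uniformizer $\pi$ and residue field $\mathbb{F}_q$ of characteristic $p$. Let $C$ be any complete algebraically closed extension of $\breve F$. We fix a connected reductive group $G$ over $F$, an element $b\in G(\breve F)$ and a geometric conjugacy class of cocharacters $\mu$. We impose no relation between $b$ and $\mu$. Let $\Gr^\circ_{G,\mu}\subset\Gr_{G,\mu}$ be the Schubert cell and the Schubert variety in the $B_\dR^+$-Grassmannian over $\Spd C$. A geometric point $y$ of $\Gr_{G,\mu}$ defines a modification $\calE_{b,y}$ of the $G$-bundle $\calE_b$ at the point $\infty$ of the Fargues--Fontaine curve. We write $\beta(y)\in B(G)$ for its isomorphism class. The fibers of $\beta$ are the Newton strata, and $\Gr^b_{G,\mu}=\beta^{-1}(1)$ is the admissible locus. For minuscule $\mu$, it is the period domain.

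For every $F$-representation $V$ of $G$, the vector bundles $\calE_{b,y}(V)$ and $\calE_b(V)$ agree away from $\infty$. Hence the Harder--Narasimhan (HN) filtration of the former induces a $\mathbb{Q}$-indexed filtration of the latter by subbundles. We denote the collection of these filtrations by $\Fil_y$.

Our test objects are the \emph{irreducible families} $f\colon Y\to\Gr_{G,\mu}$ of Definition~\ref{def-family}. They include all morphisms from irreducible rigid spaces over $C$, and also $\Gr^\circ_{G,\mu}$ and $\Gr_{G,\mu}$ themselves.

\begin{theorem}\label{mainthm}
Let $f\colon Y\to\Gr_{G,\mu}$ be an irreducible family.
\begin{enumerate}
\item The function $\beta$ attains a least value $g_Y$ on $Y$.
\item The locus $Y^\gen\subset Y$ where $\beta=g_Y$ is open, dense and connected.
\item The filtration $\Fil_y$ is defined over $C$ and independent of the geometric point $y$ of $Y^\gen$.
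\end{enumerate}
In particular, $f^{-1}(\Gr^b_{G,\mu})$ is either empty, or dense and connected.
\end{theorem}

Since $C$ is arbitrary, \cite[Theorem 1.1]{GL22} is the case where $F=\mathbb{Q}_p$, $f$ is the identity and $b\in B(G,\mu)$, the last condition ensuring that $\Gr^b_{G,\mu}\neq\emptyset$. The variant \cite[Theorem 3.2]{GL22} allows $b$ to be acceptable modulo the center, in which case the generic stratum is still basic. Those proofs bound the dimension of the complement, which says nothing about its trace on a given subvariety. Already for the identity map we obtain more.

\begin{corollary}\label{cor-schubert}
For all $F$, $G$, $b$ and $\mu$, exactly one Newton stratum of $\Gr_{G,\mu}$ has non-empty interior. It is open, geometrically dense and geometrically connected.
\end{corollary}

This covers the admissible loci in Schubert varieties of equal characteristic, studied by Hartl \cite{Har11} and Hartl--Viehmann \cite{HV17}. The next consequence says that on curves every period domain looks like Drinfeld's half-plane, and that a Zariski dense analytic germ cannot avoid a period domain.

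\begin{corollary}\label{cor-curves}
Let $Y$ be an irreducible rigid space with a morphism to $\Gr_{G,\mu}$.
\begin{enumerate}
\item If $Y$ is a curve, then $Y\setminus Y^\gen$ consists of classical points.
\item Suppose that $\mu$ is minuscule or that $\operatorname{char}F=p$, so that $\Gr_{G,\mu}$ is a projective variety. If $Z$ is the Zariski closure of the image of $Y$, then $g_Y=g_Z$.
\end{enumerate}
\end{corollary}

One would like a connectedness theorem for the other Newton strata too. They can be disconnected: Hodge--Newton decomposable strata are parabolically induced, see Wu \cite{Wu26}, and Example~\ref{ex-res} gives strata with arbitrarily many components modulo $\operatorname{Aut}(\calE_b)$. We prove the following substitute. Say that $C$-points of $\Gr_{G,\mu}$ are \emph{linked} if they are equivalent for the equivalence relation generated by lying in a common set $f(Y^\gen(C))$, with $f$ an irreducible family. Linked points lie in the same connected component of a Newton stratum. If a connected rigid space maps into a single stratum, then the images of its $C$-points are all linked.

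\begin{theorem}\label{thm-link-intro}
Let $x,y\in\Gr_{G,\mu}(C)$.
\begin{enumerate}
\item If $G$ is split, then $x$ and $y$ are linked if and only if $\Fil_x=\Fil_y$.
\item If $\mu$ is minuscule, then the points linked to $x$ are the $C$-points of $(P\cdot x)^\gen$, where $P$ is the parabolic subgroup stabilizing $\Fil_x$ at $\infty$.
\end{enumerate}
\end{theorem}

Theorem~\ref{thm-link} gives the answer for all $G$ and $\mu$. Part (2) is an analogue of Orlik's description \cite{Orl03} of the HN strata of filtered isocrystals. Being linked may be finer than lying in the same topological component, and we do not determine the topological components of the non-generic strata.

Here is the idea of the proof of Theorem~\ref{mainthm}. On an open set where $\beta$ is constant, the HN filtration forms a family, and we show that this family cannot move. In mixed characteristic, its Pl\"ucker coordinates are sections of $\BB^+$. On smooth rigid spaces these are constant, a shadow of Scholze's Poincar\'e lemma \cite{Sch13}. The same horizontality underlies the study of rigid subvarieties of $B^+_\dR$-Grassmannians by Howe--Klevdal \cite{HK23,HK26}. In equal characteristic $\BB^+$ has many sections. There we use Frobenius, in the spirit of Dwork's trick, to turn a H\"older estimate into vanishing to infinite order. A fixed filtration bounds the HN polygon from below on all of $Y$ by analytic continuation, and this gives density. Finally, we show that density over all extensions of $C$ forces connectedness. We use neither the results of \cite{GL22} nor $\ell$-adic cohomology.

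In \S2 we define irreducible families and prove the rigidity of HN filtrations. In \S3 we deduce Theorem~\ref{mainthm} and its corollaries. The remaining Newton strata are the subject of \S4.

\section{Rigidity of Harder--Narasimhan filtrations.}
\subsection{Irreducible families}\label{ss-families}
Rigid spaces are regarded as adic spaces and identified with their diamonds. A geometric point is a point with values in $\Spa(C',\calO_{C'})$, for a complete algebraically closed extension $C'$ of $C$. For a perfectoid space $S$ over $C$, we write $X_S$ for the Fargues--Fontaine curve of $S^\flat$. The completion of its structure sheaf along $\infty\colon S\to X_S$ is $\BB^+$. We put $B^+=\BB^+(C)$, choose a uniformizer $\xi\in B^+$, and put $B=B^+[1/\xi]$. HN polygons are concave. We use the following standard facts.
\begin{enumerate}
\item[(F1)] Over a geometric point, every vector bundle is a sum of bundles $\calO(s)$ with $s\in\mathbb{Q}$, and every $G$-bundle is $\calE_g$ for a unique $g\in B(G)$ \cite[Theorems II.2.14 and III.2.2]{FS21}. The class $g$ is determined by its Kottwitz invariant and its Newton point, hence by its Kottwitz invariant and the polygons of all the $\calE_g(V)$. These polygons increase with $g$.
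\item[(F2)] The loci $\{\beta\leq g\}$ are open, and the Kottwitz invariant of $\beta$ is constant on $\Gr_{G,\mu}$ \cite[\S\S III.2--III.3]{FS21}. Hence the loci $\{\beta\geq g\}$ are closed. By quasicompactness, $\beta$ takes finitely many values on $\Gr_{G,\mu}$. It is constant along specializations.
\item[(F3)] A vector bundle on $X_S$ with constant polygon has a unique filtration by subbundles that induces the HN filtration at every geometric point. Line bundles of degree $0$ on $X_S$ correspond to pro-\'etale $\underline{F^\times}$-torsors on $S$ \cite[Theorem II.2.19 and Corollary II.2.20]{FS21}.
\item[(F4)] The cell $\Gr^\circ_{G,\mu}$ is dense in $\Gr_{G,\mu}$. The locus where a section of $\BB^N$ lies in a given $\BB^+$-lattice is closed. The Grassmannian of a Levi subgroup is closed in $\Gr_G$ \cite[Lecture 19]{SW20}.
\end{enumerate}
If $\operatorname{char}F=p$, then $\BB^+(R)=R[[\pi-\zeta]]$, where $\zeta\in C$ is the image of $\pi$. In this case $\Gr_{G,\mu}$ is the analytification of a classical Schubert variety, and (F4) is classical.

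\begin{definition}\label{def-family}
A \emph{tower} of length $n$ is a sequence $Y=Y_n\to\dots\to Y_0$ of v-sheaves over $\Spd C$, where $Y_0$ is a smooth connected rigid space and each $Y_{i+1}\to Y_i$ is a torsor under a v-vector bundle. If $\operatorname{char}F=p$, we only allow $n=0$, and maps from rigid spaces to $\Gr_{G,\mu}$ are always understood to be rigid-analytic.

A map of small v-sheaves $Y\to\Gr_{G,\mu}$ over $\Spd C$ is an \emph{irreducible family} if some map $Y'\to\Gr_{G,\mu}$ from a tower factors through a map $Y'\to Y$ with dense image.
\end{definition}

For a tower, the map $Y\to Y_0$ is surjective, universally open and partially proper, since each step is v-locally an affine space. If $n>0$, its geometric fibers are towers of length $n-1$. By induction, every non-empty open subset of a tower has a $C$-point. Towers are stable under extension of $C$.

\begin{lemma}\label{lem-examples}
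Every morphism from an irreducible rigid space to $\Gr_{G,\mu}$ is an irreducible family. So are $\Gr^\circ_{G,\mu}$ and $\Gr_{G,\mu}$.
\end{lemma}
\begin{proof}
The smooth locus of a reduced irreducible rigid space is dense and connected \cite[\S2]{Con99}. This proves the first claim, and also the second if $\operatorname{char}F=p$.

In mixed characteristic, by (F4) it is enough to see that the cell is a tower. Put $K=L^+G$, let $K_m$ be its congruence subgroups, and let $H$ be the stabilizer of $\xi^\mu$. By \cite[Proposition VI.2.4]{FS21}, $K/HK_1$ is a flag variety, $K/HK_m=\Gr^\circ_{G,\mu}$ for large $m$, and the image of $H\cap K_m$ in the vector group $K_m/K_{m+1}$ is a sum of weight spaces of $\mu$. So $K_m/K_{m+1}$ acts transitively on the fibers of $K/HK_{m+1}\to K/HK_m$, and the stabilizers form a subbundle. This map is therefore a torsor under the quotient bundle.
\end{proof}

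Let $x\in\Gr_{G,\mu}(C)$. By (F1), the HN filtration of $\calE_{b,x}$ is split by a rational cocharacter. Thus the stabilizer of $\Fil_x$ in $G_B$ is parabolic. It extends uniquely to a parabolic subgroup $P\subset G_{B^+}$, which preserves the completion of $\Fil_x$ at $\infty$. We call $P$ the stabilizer of $\Fil_x$ at $\infty$.

For the rest of \S2, we fix a representation $V$ and a map $Y\to\Gr_{G,\mu}$ from a tower. We write $\calE=\calE_b(V)$ and $\calE_y=\calE_{b,y}(V)$. The modifications $\calE_y$ are given by a bounded lattice $\Lambda\subset V\otimes\BB$ on $Y$. A subbundle $\calF\subset\calE$ on $X_C$ determines a subbundle $\calF_y\subset\calE_y$ that agrees with it away from $\infty$. If $\calF$ has rank $k$ and $v$ generates the completion of $\det\calF$ at $\infty$, then
\begin{equation}\label{eq-degree}
\deg\calF_y\geq\deg\calF+j\quad\Longleftrightarrow\quad \xi^{-j}v\in\textstyle\bigwedge^k\Lambda_y .
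\end{equation}
We say that the HN filtration is \emph{constant} on an open $W\subset Y$ if there is a filtration $\calF_\bullet$ of $\calE$ on $X_C$ such that $\calF_{\bullet,y}$ is the HN filtration of $\calE_y$ for all geometric points $y$ of $W$.

\subsection{Analytic continuation in mixed characteristic}
In this subsection $\operatorname{char}F=0$. The first lemma is well known.

\begin{lemma}\label{lem-constants}
If $Z$ is a smooth connected rigid space over $C$, then $\BB^+(Z)=B^+$.
\end{lemma}
\begin{proof}
Let $z\in\BB^+(Z)$. Its reduction $\theta(z)$ modulo $\xi$ is a rigid-analytic function. It suffices to show that $\theta(z)$ is constant, because we can then subtract an element of $B^+$, divide by $\xi$ and repeat. A non-constant function is non-constant on some circle in some coordinate polydisc, so we may assume that $Z=\Spa C\langle T^{\pm1}\rangle$.

Over $C\langle T^{\pm1/p^\infty}\rangle$, the class of $z$ modulo $\xi^2$ has a unique convergent expansion $\sum_{i\in\mathbb{Z}[1/p]}a_i[T^\flat]^i$ with $a_i\in B^+/\xi^2$. A topological generator of the Galois group multiplies $[T^\flat]^i$ by $[\epsilon]^i$, where $\epsilon$ is a compatible system of primitive $p$-power roots of unity. Thus $([\epsilon]^i-1)a_i=0$. For $i\neq0$, the element $[\epsilon]^i-1$ is a unit or a uniformizer of $B^+$, so $\theta(a_i)=0$.
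\end{proof}

\begin{lemma}\label{lem-identity}
If a section $\sigma$ of a v-vector bundle on a tower $Y$ vanishes on a non-empty open subset, then $\sigma=0$.
\end{lemma}
\begin{proof}
By induction on the length, $\sigma$ vanishes on every geometric fiber of $Y\to Y_0$ that meets the given open subset. So it vanishes above a non-empty open subset of $Y_0$.

Cover $Y_0$ by connected affinoids $\Spa A$ that map to a torus $\Spa C\langle T_1^{\pm1},\dots,T_d^{\pm1}\rangle$ by a composite of rational embeddings and finite \'etale maps. As $Y_0$ is connected, it suffices to prove the following: if $\sigma$ vanishes above a non-empty rational subset $\Spa A_1\subset\Spa A$, then it vanishes above $\Spa A$. Adjoining the $p$-power roots of the $T_j$ gives a perfectoid algebra
\[
\tilde A=\widehat{\bigoplus}_{i\in(\mathbb{Z}[1/p]\cap[0,1))^d}\,A\,T^i,
\]
and likewise $\tilde A_1$, see \cite[\S4]{Sch13}. The map $A\to A_1$ is injective. Comparing coefficients, so is
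\begin{equation}\label{eq-injective}
\tilde A\langle U_1^{1/p^\infty},\dots,U_N^{1/p^\infty}\rangle\longrightarrow\tilde A_1\langle U_1^{1/p^\infty},\dots,U_N^{1/p^\infty}\rangle
\end{equation}
for every $N$. Let $S_N$ be the affinoid perfectoid space attached to the source.

Every geometric point $y$ of $Y$ above $\Spa A$ lifts along some map $S_N\to Y$ over $Y_0$. Indeed, suppose that we have such a map to $Y_i$. On an affinoid perfectoid space, v-vector bundles are finite projective modules and have no higher v-cohomology \cite[\S17.1]{SW20}. So the pullback of $Y_{i+1}$ to $S_N$ is a vector bundle, hence a quotient of some $\mathbb{A}^k_{S_N}$. We lift the point, rescale the coordinates so that it lies in the unit polydisc, and extract $p$-power roots. This gives the required map $S_{N+k}\to Y_{i+1}$.

The pullback of $\sigma$ to $S_N$ is an element of a finite projective module that dies after base change along the injection \eqref{eq-injective}. It is therefore zero, and $\sigma(y)=0$. Since perfectoid algebras are uniform, a section vanishing at all geometric points is zero.
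\end{proof}

\subsection{Frobenius estimates in equal characteristic}
In this subsection $\operatorname{char}F=p$ and $\xi=\pi-\zeta$. Let $D^d=\Spa C\langle T_1,\dots,T_d\rangle$, and let $S=\Spa R$ be its completed perfection.

\begin{lemma}\label{lem-circles}
Let $S'=\Spa R'\to S$ be a torsor under a profinite group. For $u\in R'$ and $0<r\leq1$, let $\|u\|_r$ be the supremum of $|u(t)|$ over the geometric points $t$ of $S'$ with $\max_j|T_j(t)|\leq r$. If $\|u\|_r=O(r^N)$ as $r\to0$ for every $N$, then $\|u\|_r=0$ for all $r<1$.
\end{lemma}
\begin{proof}
We first prove the three circles inequality
\begin{equation}\label{eq-circles}
\|u\|_r^k\leq\|u\|_{r^k}\,\|u\|_1^{k-1}\qquad(k\geq1).
\end{equation}
For $u=\sum c_\alpha T^\alpha\in R$ it follows from $\|u\|_r=\max|c_\alpha|r^{|\alpha|}$. Next, let $u$ come from a finite quotient of the torsor, with characteristic polynomial $X^n+a_1X^{n-1}+\dots+a_n$ over $R$. Then $\|u\|_r=\max_j\|a_j\|_r^{1/j}$, so \eqref{eq-circles} holds for $u$. Such elements are dense in $R'$, so \eqref{eq-circles} holds in general.

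Now insert $\|u\|_{r^k}\leq c_Nr^{kN}$, take $k$-th roots and let $k\to\infty$. We get $\|u\|_r\leq r^N\|u\|_1$ for every $N$.
\end{proof}

\begin{lemma}\label{lem-equal-char}
Suppose that $Y=D^d$ and that the polygon of $\calE_y$ is independent of $y$. Then the HN filtration is constant on a smaller polydisc around the origin.
\end{lemma}
\begin{proof}
Let $\calE'$ be the modified bundle on $X_S$. Let $\calF'$ be a step of the filtration given by (F3), say of rank $k$ and degree $\delta$. Put
\[
\calL=(\det\calF')(-\delta)\ \subset\ \calV=(\textstyle\bigwedge^k\calE')(-\delta),\qquad\calN=\calV_0/\calL_0,
\]
where the subscript denotes the fiber at the origin. By (F1), the slopes of $\calN$ are negative. Away from $\infty$, the bundle $\calV$ is the pullback of $\calV_0$. A subbundle is determined by its Pl\"ucker line, so we must show that the meromorphic map $\calL\dashrightarrow\calN$ vanishes near the origin.

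By (F3), $\calL$ corresponds to an $\underline{F^\times}$-torsor. The induced $\mathbb{Z}$-torsor is \'etale, so it is trivial near the origin. After shrinking and rescaling the polydisc, $\calL$ thus has a generating section over an $\underline{\calO_F^\times}$-torsor $S'=\Spa R'\to S$. Let $\eta$ be the image of this section in $\calN$. It has a pole of order at most $m$ along $\infty$, for some $m$. The lattice of $\calV$ is defined over $C\langle T\rangle[[\xi]]$ and specializes to that of $\calV_0$ at $T=0$. Hence the polar part of $\eta$ has coefficients in the ideal $I=(T_1,\dots,T_d)R'$.

The curve $X_{S'}$ is the quotient of the punctured disc $0<|\pi|<1$ over $S'$ by the Frobenius $\varphi$, which raises coefficients to the $q$-th power and fixes $\pi$. By (F1), we can view $\eta$ as a vector of meromorphic functions with $\varphi(\eta)=A\eta$, where $A$ is an invertible matrix over $F$ and some power $A^h$ is diagonal with negative powers of $\pi$ as entries. Let $\sigma$ be a coordinate of $\eta$, and put $q'=q^h$. Then
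\begin{equation}\label{eq-frobenius}
\varphi^h(\sigma)=\pi^{-e}\sigma\quad\text{for some }e>0.
\end{equation}
The poles of $\sigma$ lie at the points $\zeta^{q^j}$ for $j\in\mathbb{Z}$. The equation $\varphi(\eta)=A\eta$ shows that for $j\geq0$ their polar parts have coefficients in $I$.

Fix $\rho\in|C^\times|$ with $|\zeta|<\rho<|\zeta|^{1/q}$. The poles in the annulus $\rho^{q'}\leq|\pi|\leq\rho$ are those with $0\leq j<h$, and none is on its boundary. On this annulus write $\sigma=\sigma^{\mathrm{hol}}+\sigma^{\mathrm{pol}}$, where $\sigma^{\mathrm{pol}}$ is the sum of these polar parts. Specialize at a geometric point $t$ of $S'$ with $\max|T_j(t)|\leq r$. On both boundary circles, the Gauss norm of $\sigma^{\mathrm{pol}}$ is at most $cr$, with $c$ independent of $t$ and $r$. We claim that
\begin{equation}\label{eq-min}
\min\bigl(|\sigma|_\rho,\,|\sigma|_{\rho^{q'}}\bigr)\leq cr.
\end{equation}
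Suppose not. Let $n$ and $n'$ be the largest indices of dominant terms in the Laurent expansions of $\sigma$ on the outer and the inner circle. They are also the corresponding indices for $\sigma^{\mathrm{hol}}$. This function has a single Laurent expansion on the whole annulus, so $n'\leq n$. But \eqref{eq-frobenius} gives $n'=n+e$, a contradiction.

Equation \eqref{eq-frobenius} also gives $|\sigma|_{\rho^{q'}}=\rho^{q'e}|\sigma|_\rho^{q'}$. So \eqref{eq-min} yields $|\sigma|_\rho\leq c'r^{1/q'}$, with $c'$ independent of $t$ and $r$.

Let $\tau$ be a non-zero section of $\calO(1)$ on $X_C$ vanishing at $\infty$, so that $\varphi(\tau)=\pi\tau$. The function $\tau^m\sigma$ is holomorphic, say $\tau^m\sigma=\sum_{i\in\mathbb{Z}}u_i\pi^i$ with $u_i\in R'$. Our estimate shows that $\|u_i\|_r=O(r^{1/q'})$ for each $i$. With $a=mh-e$, equation \eqref{eq-frobenius} reads $u_i=u_{i+a}^{q'}$. Iterating, we obtain
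\[
\|u_i\|_r=\|u_{i+Na}\|_r^{(q')^N}=O\bigl(r^{(q')^{N-1}}\bigr)\quad\text{for all }N\geq1.
\]
By Lemma~\ref{lem-circles}, $\sigma$ vanishes above every polydisc of radius $r<1$.
\end{proof}

\subsection{Harder--Narasimhan filtrations on towers}
Now $F$ is arbitrary again.

\begin{proposition}\label{prop-rigidity}
Let $W$ be a non-empty open subset of the tower $Y$ on which $\calE_y$ has constant polygon $\mathsf{P}$, with vertices $(k_i,\delta_i)$. There is a filtration $\calF_\bullet$ of $\calE$ on $X_C$ with $\operatorname{rk}\calF_i=k_i$ and
\[
\deg\calF_{i,y}\geq\delta_i\quad\text{for all geometric points $y$ of $Y$.}
\]
Consequently, the polygon of every $\calE_y$ lies on or above $\mathsf{P}$. If it equals $\mathsf{P}$, then $\calF_{\bullet,y}$ is the HN filtration of $\calE_y$.
\end{proposition}
\begin{proof}
The last two assertions follow from the first, because a subbundle whose rank and degree form a vertex of the HN polygon is a step of the HN filtration. We argue by induction on the length $n$.

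We first show that the HN filtration is constant after shrinking $W$. If $\operatorname{char}F=p$, we apply Lemma~\ref{lem-equal-char} to a polydisc in $W$. Suppose that $\operatorname{char}F=0$, and consider one step of the HN filtration, of rank $k$. By (F3), the completion of its determinant along $\infty$ is an invertible $\BB^+$-module
\[
\calL\subset\textstyle\bigwedge^k\Lambda\subset\bigwedge^kV\otimes\BB=\BB^N
\]
on $W$. Let $j$ be maximal with $\calL\subset\xi^j(\BB^+)^N$. One of the coordinate maps $\calL/\xi\to\xi^j\BB^+/\xi^{j+1}$, say the first, is non-zero. Shrink $W$ to the open locus where it is invertible. Then $\calL$ is generated by $\xi^j(1,z_2,\dots,z_N)$ with $z_l\in\BB^+(W)$.

Let $W_0$ be the open image of $W$ in $Y_0$. If $n>0$, the proposition applies to the geometric fibers of $Y\to Y_0$, and shows that the $z_l$ are constant on each geometric fiber of $W\to W_0$. So the two pullbacks of $z_l$ to $W\times_{W_0}W$ agree at all geometric points, and hence agree. The map $W\to W_0$ is a v-cover, being an open subspace of an iterated affine bundle that meets every fiber. Thus, for any $n$, the $z_l$ come from $W_0$. After replacing $W_0$ by a connected component, Lemma~\ref{lem-constants} gives $z_l\in B^+$.

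Choose $w\in W(C)$, and let $\calF\subset\calE$ be the subbundle for which $\calF_w$ is the HN step of rank $k$. For every geometric point $y$ of $W$, the bundle $\calF_y$ and the HN step of $\calE_y$ have the same Pl\"ucker line at $\infty$. So they have the same generic fiber, and are equal. We repeat this for the other steps.

In both characteristics we now have a filtration $\calF_\bullet$ with $\deg\calF_{i,y}=\delta_i$ on $W$. By \eqref{eq-degree}, the inequality $\deg\calF_{i,y}\geq\delta_i$ says that a fixed vector $v'\in\bigwedge^{k_i}V\otimes B$ lies in the fiber at $y$ of $\Lambda'=\bigwedge^{k_i}\Lambda$. Let $j\geq0$ be minimal such that $\xi^jv'$ is a section of $\Lambda'$ over $Y$. If $j>0$, its image in the vector bundle $\Lambda'/\xi\Lambda'$ vanishes on $W$. It then vanishes on $Y$, by Lemma~\ref{lem-identity} if $\operatorname{char}F=0$ and by the usual identity theorem otherwise. This contradicts minimality, so $j=0$.
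\end{proof}

\section{\texorpdfstring{$Y^\gen$}{The generic stratum} is connected}
We prove Theorem~\ref{mainthm} together with a supplement needed for Corollary~\ref{cor-curves}.

\begin{theorem}\label{thm-precise}
Assertions {\rm(1)--(3)} of Theorem~\ref{mainthm} hold for every irreducible family $Y$. Moreover, for each step $\calF$ of the filtration in {\rm(3)}, the degree of $\calF_y$ at any point of $Y$ is at least its degree on $Y^\gen$.
\end{theorem}
\begin{proof}
Suppose first that $Y$ is a tower. Let $O\subset Y$ be a non-empty open subset, and let $g$ be a minimal value of $\beta$ on $O$. By (F2), $\beta$ is constant on the non-empty open subset $O\cap\{\beta\leq g\}$. If $g'$ is another value taken on a non-empty open subset of $Y$, then Proposition~\ref{prop-rigidity} shows that $g$ and $g'$ have the same polygon in every representation. So $g=g'$ by (F1) and (F2). Hence $g$ does not depend on $O$, and $\beta^{-1}(g)$ is dense.

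The closed set $\{\beta\geq g\}$ is therefore all of $Y$. Thus $g=g_Y$ is the least value, and $Y^\gen=\{\beta\leq g\}$ is open. Assertion (3) and the supplement follow from Proposition~\ref{prop-rigidity} with $W=Y^\gen$. The same argument applies over any complete algebraically closed $C'\supset C$, and the values of $\beta$ do not change. So $Y^\gen$ stays dense after every such base change.

We prove connectedness by induction on the length. Let $U$ be the image of $Y^\gen$ in $Y_0$. It is open, and dense after every base change. It is stable under specialization, because $Y^\gen$ is and $Y\to Y_0$ is partially proper. By Lemma~\ref{lem-dense-connected} below, $U$ is connected, which settles length $0$. In general, suppose that $Y^\gen$ is a disjoint union of two non-empty open subsets. Their images in $U$ are open and must meet, so they share a $C$-point $t$. Then $Y^\gen\cap Y_t$ is disconnected. But this is the generic stratum of the shorter tower $Y_t$, a contradiction.

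For a general family, choose a tower $Y'\to Y$ with dense image. The condition $\beta\geq g_{Y'}$ and the degree inequalities are closed, by (F2), (F4) and \eqref{eq-degree}. So they hold on all of $Y$. This gives (1), (3), the supplement and the openness of $Y^\gen$. Finally, $Y^\gen$ contains the image of $Y'^{\,\gen}$, which is connected and dense in $Y$. Hence $Y^\gen$ is connected and dense.
\end{proof}

The class $1\in B(G)$ is basic, hence minimal, so the last sentence of Theorem~\ref{mainthm} follows. Corollary~\ref{cor-schubert} follows by Lemma~\ref{lem-examples}. The remaining lemma uses a homotopy of the kind introduced by Berkovich \cite[Chapter 6]{Ber90}.

\begin{lemma}\label{lem-dense-connected}
Let $Z$ be a smooth connected rigid space over $C$, and let $U\subset Z$ be open and stable under specialization. If $U_{C'}$ is dense in $Z_{C'}$ for every complete algebraically closed $C'\supset C$, then $U$ is connected.
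\end{lemma}
\begin{proof}
If two open subsets of $Z$ meet, then so do their traces on $U$. We may therefore assume that $Z=\Spa A$ has an \'etale map $T\colon Z\to\mathbb{A}^d$. After rescaling $T$, the implicit function theorem gives a map $e\colon Z\times D^d\to Z$ with $e(y,0)=y$ and $T(e(y,z))=T(y)+z$, where $D^d$ is the closed unit polydisc. For a geometric point $y$, the map $e(y,-)$ is an open immersion.

For $a\in A$, write $e^*a=\sum a_\alpha X^\alpha\in A\langle X_1,\dots,X_d\rangle$. The formula
\[
|a(h(y,r))|=\max_\alpha|a_\alpha(y)|\,r^{|\alpha|}
\]
defines a map $h\colon\calM(A)\times[0,1]\to\calM(A)$ on the Berkovich spectrum, with $h(y,0)=y$. It is continuous because $a_\alpha\to0$.

We claim that $h(y,r)\in U$ for $r>0$. Choose a $C'$-point $(y',z)$ of $Z\times D^d$ lying over the Gauss point of radius $r$ in the fiber above $y$. For $a\in A$, put $\phi=\sum a_\alpha(y')X^\alpha$. Then $|\phi(z)|$ equals the Gauss norm $|\phi|_r$. If $z'\in D^d(C')$ satisfies $|z'-z|\leq r'<r$, then $|\phi(z')-\phi(z)|\leq(r'/r)|\phi|_r$, so $|\phi(z')|=|\phi|_r$. Hence all the points $e(y',z')$ lie over $h(y,r)$. For $r'\in|C^\times|$ they are the $C'$-points of an open subset of $Z_{C'}$. By density one of them lies in $U_{C'}$, which proves the claim.

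Thus $U\cap\calM(A)$ contains the connected dense set $h(\calM(A)\times(0,1])$, and is connected. The open subsets of $Z$ that are stable under specialization correspond bijectively to the open subsets of $\calM(A)$. So $U$ is connected.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor-curves}]
For (1), we may assume that $Y$ is a smooth connected affinoid with an \'etale coordinate $T$. It suffices to treat a non-classical point $y$ of rank one. Then $\varepsilon=\inf_{c\in C}|(T-c)(y)|$ is positive. Lift $y$ to a $C'$-point $y'$, and choose a disc $D\subset Y_{C'}$ around $y'$ on which $|T-T(y')|\leq\varepsilon/2$. For each $c\in C$, the function $|T-c|$ is constant on $D$. So the Berkovich space of $D$ maps into the finite fiber of $T$ through $y$. Being connected, it maps to $y$. Since $D$ meets the generic stratum, $y\in Y^\gen$.

For (2), we claim that the degree inequalities of Theorem~\ref{thm-precise} define Zariski closed subsets of $\Gr_{G,\mu}(C)$. If $\operatorname{char}F=p$, this is clear from \eqref{eq-degree}. If $\mu$ is minuscule, these subsets are analytically closed and invariant under the stabilizer $P$ of the filtration at $\infty$. The claim follows because $P$ has finitely many orbits on the flag variety. Hence the inequalities hold on $Z(C)$, and the polygons of $g_Z$ lie on or above those of $g_Y$. Since also $g_Z\leq g_Y$, the two are equal.
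\end{proof}

\begin{remark}
Theorem~\ref{mainthm} does not extend to connected pro-finite-\'etale covers of smooth curves. Take $G=\GL_2$ over $\mathbb{Q}_p$, $b=1$, and the Hodge--Tate period map from a connected component of the perfectoid modular curve to $\mathbb{P}^1$. The preimage of the open stratum is the supersingular locus \cite[\S III.3]{Sch15}, which is non-empty and not dense.
\end{remark}

\section{Linking points in arbitrary Newton strata}
By Theorem~\ref{mainthm}, linked points induce the same filtration. So we fix $x\in\Gr_{G,\mu}(C)$, put $\Fil=\Fil_x$, and call a geometric point $y$ \emph{adapted} if $\Fil_y=\Fil$.

Let $P=U\rtimes M$ be a Levi decomposition over $B^+$ of the stabilizer of $\Fil$ at $\infty$. A central rational cocharacter $\chi$ of $M$ splits the completion of $\Fil$, and gives gradings $V\otimes B^+=\bigoplus_sV_s$. By the Iwasawa decomposition, every $C'$-point $y$ of $\Gr_G$ can be written as $u\bar y$, with $u\in U(\BB(C'))$ and a unique $\bar y\in\Gr_M(C')$.

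Consider the filtration that $\Fil$ induces on $\calE_{b,y}(V)$. Its graded piece $\gr^s\calE_{b,y}(V)$ is the modification of $\gr^s\calE_b(V)$ by the lattice $\bar yV_s$. The point $y$ is adapted if and only if each $\gr^s\calE_{b,y}(V)$ is semistable of slope $s$. In particular, $y$ is adapted if and only if $\bar y$ is.

\begin{definition}
Let $\Sigma$ be the finite set of $M$-dominant cocharacters $\lambda$ such that $\Gr^\circ_{M,\lambda}$ is contained in $\Gr_{G,\mu}$ and has an adapted $C$-point. We give $\Sigma$ the Bruhat order of $M$. Its \emph{components} are those of its comparability graph. We write $\lambda(y)$ for the index of the cell containing $\bar y$.
\end{definition}

\begin{theorem}\label{thm-link}
A point $y\in\Gr_{G,\mu}(C)$ is linked to $x$ if and only if it is adapted and $\lambda(x)$ and $\lambda(y)$ lie in the same component of $\Sigma$.
\end{theorem}
\begin{proof}
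We start with an observation.
\begin{itemize}
\item[($*$)] If an irreducible family $Y$ has an adapted geometric point, and the degrees of all the $\gr^s\calE_{b,y}(V)$ are constant on $Y$, then the adapted points of $Y$ are exactly those of $Y^\gen$.
\end{itemize}
Indeed, $\Fil$ forces all polygons on $Y$ to lie on or above those at an adapted point. So adapted points are generic, and the converse follows from Theorem~\ref{mainthm}(3). The degrees are constant on each Schubert variety $\Gr_{M,\lambda}$. By Lemma~\ref{lem-examples}, those contained in $\Gr_{G,\mu}$ are irreducible families.

Let $y=u\bar y\in\Gr_{G,\mu}(C)$, and let $\chi'$ be an integral positive multiple of $\chi$. The map $a\mapsto u(a)=\chi'(a)u\chi'(a)^{-1}$ extends to a morphism $\mathbb{A}^1_B\to U_B$ with $u(0)=1$. We obtain a map $\BB^+\to\Gr_G$ given by $a\mapsto u(a)\bar y$. Since $u(a)$ is polynomial in $a$, this map factors through $\BB^+/\xi^N$ for large $N$. This quotient is a tower, and is an affine space if $\operatorname{char}F=p$. On the dense locus of units the map is $a\mapsto\chi'(a)y$, so it lands in $\Gr_{G,\mu}$. In particular $\bar y\in\Gr_{G,\mu}$, and the same holds for all geometric points by base change.

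If $y$ is adapted, then so is every point of this family. So $y$ is linked to $\bar y$, and $\lambda(y)\in\Sigma$. If $\lambda\leq\lambda'$ in $\Sigma$, then by ($*$) the adapted $C$-points of both cells lie in $(\Gr_{M,\lambda'})^\gen$, so they are all linked. This proves that the condition is sufficient.

Conversely, let $Y$ be an irreducible family such that $Y^\gen$ has an adapted point. Then all points of $Y^\gen$ are adapted. For a perfectoid space $S\to Y^\gen$, the relative HN filtration of (F3) agrees with $\Fil$ away from $\infty$. So the completions of its graded pieces are lattices in the $V_s\otimes\BB(S)$. Their direct sum is an exact tensor functor in $V$, as can be checked at geometric points. It therefore defines an $S$-point of $\Gr_G$, whose value at $y$ is $\bar y$. By (F4), $y\mapsto\bar y$ is thus a morphism $Y^\gen\to\Gr_M$.

Every cell met by this morphism has an adapted geometric point. By ($*$) it has an adapted $C$-point, so its index lies in $\Sigma$. If these indices met several components of $\Sigma$, the corresponding Schubert varieties would split $Y^\gen$ into disjoint non-empty closed subsets. This is impossible since $Y^\gen$ is connected.
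\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-link-intro}]
Suppose that $\mu$ is minuscule. The elements of $\Sigma$ are minuscule for $M$, so they are pairwise incomparable. By the Bruhat decomposition, the locus where $\lambda(y)=\lambda(x)$ is the orbit $P\cdot x$. Now (2) follows from Theorem~\ref{thm-link} and ($*$).

Suppose that $G$ is split. It suffices to find a common lower bound in $\Sigma$ for any $\lambda,\lambda'\in\Sigma$. In this case $\Fil$ is a reduction of $\calE_b$ to a standard parabolic over $F$. We identify $M$ with its split Levi quotient, and let $\calE_M$ be the induced $M$-bundle. A point $z$ of $\Gr_M\cap\Gr_{G,\mu}$ is adapted exactly when $\calE_{M,z}$ is isomorphic to the semistable Levi bundle of the HN reduction of $\calE_{b,x}$. Equivalently, $\calE_{M,z}$ is semistable and $z$ has the same class in $\pi_1(M)$ as $\bar x$.

Hence $\lambda'=\lambda+\sum n_i\alpha_i^\vee$ with $n_i\in\mathbb{Z}$, where the $\alpha_i^\vee$ are the simple coroots of $M$. Following Stambridge \cite{Ste98}, put
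\[
\lambda''=\lambda+\sum\min(n_i,0)\,\alpha_i^\vee .
\]
For each $i$, the number $\langle\alpha_i,\lambda''\rangle$ is at least one of $\langle\alpha_i,\lambda\rangle$ and $\langle\alpha_i,\lambda'\rangle$. So $\lambda''$ is $M$-dominant, and $\lambda''\leq\lambda,\lambda'$. To show that $\lambda''\in\Sigma$, we must prove that the generic modification of $\calE_M$ over $\Gr_{M,\lambda''}$ is semistable.

Suppose that it is not. By Theorem~\ref{mainthm} for $M$, its HN reduction comes from a fixed reduction of $\calE_M$. Coarsen this to a maximal parabolic $Q\subset M$. Let $\delta(z)$ be the degree of the subbundle of $\operatorname{ad}\calE_{M,z}$ given by the nilradical of $\operatorname{Lie}Q$. Then $\delta>0$ on the generic stratum, and hence on all of $\Gr_{M,\lambda''}$ by \eqref{eq-degree} and (F4).

Let $\omega$ be the sum of the roots in that nilradical. For a Borel contained in $Q$, we have $\delta=\delta(1)-\langle\omega,\nu\rangle$ on the semi-infinite orbit of $\xi^\nu$. So for every dominant $\gamma$, the minimum of $\delta$ on $\Gr_{M,\gamma}$ is $\delta(1)-\langle\omega,\gamma\rangle$. Since $\omega$ kills all simple coroots but one, $\langle\omega,\lambda''\rangle$ equals $\langle\omega,\lambda\rangle$ or $\langle\omega,\lambda'\rangle$. Thus $\delta>0$ on all of $\Gr_{M,\lambda}$ or on all of $\Gr_{M,\lambda'}$. This is absurd, since both contain semistable points.
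\end{proof}

\begin{example}\label{ex-res}
The splitness assumption cannot be removed from Theorem~\ref{thm-link-intro}(1). Let $F'/F$ be separable of degree $d$, and let $G=\operatorname{Res}_{F'/F}\GL_2$. Let $\calE_b$ be the bundle $\calO(N)\oplus\calO$ on the curve of $F'$, with $N>d$. Choose $\mu$ so that $\Gr_{G,\mu}=(\mathbb{P}^1)^d$ classifies the subsheaves cut out by lines $\ell_1,\dots,\ell_d$ in the fibers at the $d$ points above $\infty$. If exactly $k$ of the $\ell_i$ differ from the fiber of $\calO(N)$, then the modification is $\calO(N-k)\oplus\calO(k-d)$, and its HN filtration is induced by $\calO(N)$. So this Newton stratum is a disjoint union of $\binom dk$ copies of $\mathbb{A}^k$. Each copy is stable under $\operatorname{Aut}(\calE_b)$, and all of them carry the same filtration.
\end{example}

\end{document}
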